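# The Homological Fundamental Lemma for Multiplicative Affine Springer Fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a finite field of any characteristic, $G$ a reductive group over $k[[\pi]]$, and $H$ an unramified elliptic endoscopic group. We prove that the fundamental lemma for the spherical Hecke algebra comes from an isomorphism, in each degree, between the localized homology groups of the multiplicative affine Springer fibers of $G$ and $H$. No purity hypothesis is needed, and the conjugacy classes may be wildly ramified.

## 1. Introduction

In this paper, we lift the endoscopic fundamental lemma for the spherical Hecke algebra from an equality of numbers to an isomorphism of homology groups. The notation is fixed in §2, where Theorem 2.5 gives a finer statement.

**Theorem 1.1.** *Let $k=\mathbb F_q$ have any characteristic $p$, and put $\mathcal O=k[[\pi]]$ and $F=k((\pi))$. Let $G$ be a reductive group scheme over $\mathcal O$, $(H,\kappa,\xi)$ an unramified elliptic endoscopic datum, and $V$ a representation of ${}^LG$. Let $\gamma\in G(F)$ and $\gamma_H\in H(F)$ be matching strongly regular semisimple elements, with centralizer $T$ and multiplicative affine Springer fibers $\mathcal X_G$ and $\mathcal X_H$. Then for every $i$ there is a $\pi_0(LT)$-equivariant map*
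$$H_i(\mathcal X_G,\mathrm{IC}^V)\longrightarrow H_{i-d}(\mathcal X_H,\mathrm{IC}^{V\circ\xi})$$
*which becomes an isomorphism after localization at $\kappa$ and carries $\Delta\sigma^{\rm ss}$ to $\sigma^{\rm ss}$. Here $d$ is the difference of the discriminant valuations, $\sigma^{\rm ss}$ is the semisimple part of Frobenius, and $\Delta$ is the transfer factor, with the sign specified in (2.2).*

The numerical identity is known in full. Ngô [Ng10] proved it for Lie algebras, and the group version over $p$-adic fields followed through work of Waldspurger and Hales [Wal06, Ha95]. Over $F$, Casselman, Cely and Hales [CCH19] obtained it for large $p$. Wang [Wa24] proved it for $p$ larger than twice the Coxeter number, using multiplicative Hitchin fibrations. Bartling and Ito [BI26] then reached every $p$ by the method of close fields.

Less was known about the local homology. Goresky, Kottwitz and MacPherson [GKM04] proved the Lie algebra analogue of Theorem 1.1 for unramified elements, assuming that the homology is pure. The geometric stabilization theorems of [Ng10] and [Wa24] compare global fibers in good characteristic. They see a local fiber only modulo a lattice, and so do not give the module structure. For unramified elements, [Wa24] also compares irreducible components, in its *asymptotic fundamental lemma*, and raises the question of ramified elements.

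**1.2.** Theorem 1.1 covers all degrees, all strongly regular elements and all characteristics. Its top degree gives an asymptotic fundamental lemma for ramified elements. For trivial $V$, it shows that the localized homology of $\mathcal X_G$ vanishes below degree $d$. Taking traces recovers the main theorem of [Wa24] and its extension in [BI26], since Harish-Chandra descent reduces those identities to elliptic data.

We use the numerical identity as an input, and do not give a new proof of it. We make no homological claim for non-elliptic data, nor about the unipotent part of Frobenius.

**1.3.** As in [Ng10, Wa24], the numerical identity and purity give an abstract isomorphism between two complexes on a Hitchin base. The main step is to realize such an isomorphism by a correspondence along which the Higgs bundles of $G$ and $H$ have the same associated $T$-torsor, up to torsion. A correspondence of this kind can be twisted by unipotent local systems, and these recover the module structure.

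The use of moving boundary points to obtain smoothness is due to Wang [Wa24], and the freeness statement in 5.7 is a form of [Ng10, §7.4]. An endoscopic correspondence between parabolic Hitchin spaces appears in [Yu09]. Our argument needs no regular centralizer over the whole base and no codimension estimate, which is why it works for all $p$.

**1.4. Structure of this Paper.** Section 2 contains the local theory and Section 3 the global geometry. Section 4 compares traces, and Section 5 constructs the correspondence. In Section 6 we return to the local statement.

## 2. Multiplicative Affine Springer Fibers

In this section we define the local objects, state the main result precisely, and compute some simple cases.

**2.1.** Put $\breve{\mathcal O}=\bar k[[\pi]]$ and $\breve F=\bar k((\pi))$. Cohomology is taken over $\bar k$ with coefficients in $\bar{\mathbb Q}_\ell$, and a square root of $q$ is fixed. Frobenius $\sigma$ acts on cohomology, and on homology by transposition. We write $\mathrm{str}$ for the alternating trace. The stacks whose cohomology we take have finite diagonal, so proper base change and the theory of weights [BBD82] apply. We ignore universal homeomorphisms.

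Let $\mathbf T$ be the maximal torus of the pinned split form of $G$, with cocharacter lattice $X_*$ and Weyl group $W$. We form $L$-groups using a finite quotient $\Gamma$ of $\mathrm{Gal}(\bar k/k)$. The embedding $\xi\colon{}^LH\to{}^LG$ identifies $\check H$ with the connected centralizer of $\kappa\in\check{\mathbf T}$. As usual, we take $\kappa$ of finite order and centralized by the image of $\xi$. Thus $W_H\rtimes\Gamma$ is a subgroup of $W\rtimes\Gamma$ fixing $\kappa$. The datum is *elliptic* if the centers of $G$ and $H$ have the same split rank.

**2.2.** Let $f^V$ be the spherical function whose Satake transform is the character of $V$. The Satake sheaf $\mathrm{IC}^V$ on $\mathrm{Gr}_G$ is perverse and pure of weight $0$. Over every finite extension of $k$, its trace function is $\epsilon f^V$, where $\epsilon=(-1)^{\langle2\rho,\lambda\rangle}$ on the component of $\pi^\lambda$ [Zh17].

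Let $\Delta_0=\Delta_0(\gamma_H,\gamma)$ be the Langlands–Shelstad transfer factor [LS87], normalized by the pinning as in [Wa24]. For function fields, including the product formula, see also [Di21]. By [BI26, Theorem 7.4], in every characteristic and for every unramified datum,
$$\Delta_0\,\mathbf O^\kappa_\gamma(f^V)=\mathbf{SO}_{\gamma_H}(f^{V\circ\xi}).\tag{2.1}$$
Summing over the roots of $G$ that are not roots of $H$, put
$$d=\sum_\alpha\mathrm{val}(1-\alpha(\gamma)),\qquad \Delta=(-1)^d\epsilon(\gamma)\epsilon_H(\gamma_H)\Delta_0 .\tag{2.2}$$
Then $|\Delta_0|=q^{-d/2}$.

**2.3.** Let $\mathcal X_G\subset\mathrm{Gr}_G$ be the reduced locus where $g^{-1}\gamma g$ lies in the support of $\mathrm{IC}^V$. We pull $\mathrm{IC}^V$ back to it along $g\mapsto g^{-1}\gamma g$. The loop group $LT$ acts on this pair. Its component group is $\Pi=X_*(T)_I$, where $I$ is inertia. The sign of this identification is chosen to match the Tate–Nakayama pairing in (2.1).

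The scheme $\mathcal X_G$ is locally of finite type. Any subgroup $\Lambda$ of finite index in $\{\mu(\pi):\mu\in X_*(T)^I\}$ acts freely on it with proper quotient; see [KL88, Ch22, BI26]. This holds over any algebraically closed residue field, since it rests only on $T\backslash G\to G$ being a closed embedding and on $H^1(\breve F,T)=0$.

Define
$$H_i(\mathcal X_G,\mathrm{IC}^V)=\varinjlim_{\mathcal X'}H^i(\mathcal X',\mathrm{IC}^V)^*,$$
where $\mathcal X'$ runs over the closed subschemes of finite type. This is a finitely generated module over $R=\bar{\mathbb Q}_\ell[\Pi]$. The character $\kappa$ defines a maximal ideal $\mathfrak m\subset R$. The same definitions apply to $H$ and $V\circ\xi$, with the same $R$ and $\mathfrak m$.

**2.4.** Choose a $\sigma$-stable $\Lambda\subset\ker\kappa$. A finite-dimensional unipotent representation $L$ of $\Pi$ defines a local system on $\mathcal X_G/\Lambda$. Put
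$$\mathbb H^i_G(L)=H^i(\mathcal X_G/\Lambda,\mathrm{IC}^V\otimes L)_\kappa ,$$
the $\kappa$-eigenspace of the finite group $\Pi/\Lambda$. It does not depend on $\Lambda$. Define $\mathbb H_H(L)$ in the same way.

Let $L_j$ be the space of polynomial functions of degree $<j$ on $\Pi$, with its natural Frobenius action. We omit the trivial representation $L_1$ from the notation. The Lefschetz formula gives
$$\mathrm{str}(\sigma\mid\mathbb H_G)=\epsilon(\gamma)\,\mathbf O^\kappa_\gamma(f^V),\qquad \mathrm{str}(\sigma\mid\mathbb H_H)=\epsilon_H(\gamma_H)\,\mathbf{SO}_{\gamma_H}(f^{V\circ\xi}),\tag{2.3}$$
when $G(\mathcal O)$, $H(\mathcal O)$ and the Iwahori subgroup of $T(F)$ have volume $1$; see [GKM04, §15] and [Ng10, §8.2].

**Theorem 2.5.** *Under the hypotheses of Theorem 1.1, there are isomorphisms*
$$\mathbb H_H^{i-d}(L)\xrightarrow{\ \sim\ }\mathbb H_G^i(L),$$
*natural in $L$, which for $L=L_j$ carry $\sigma^{\rm ss}$ to $\Delta\sigma^{\rm ss}$.*

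**2.6.** Theorem 2.5 implies Theorem 1.1. Indeed, there is a spectral sequence of $R$-modules
$$\mathrm{Tor}^R_a\bigl(H_b(\mathcal X_G,\mathrm{IC}^V),R/\mathfrak m^j\bigr)\Longrightarrow\mathbb H_G^{a+b}(L_j)^*,$$
where $R$ acts on the abutment through endomorphisms of $L_j$. By the Artin–Rees lemma, $\varprojlim_j\mathbb H^i_G(L_j)^*$ is the $\mathfrak m$-adic completion of $H_i(\mathcal X_G,\mathrm{IC}^V)$. The same holds for $H$, so we get an equivariant isomorphism of completions.

The $R$-linear maps between the two homology modules are dense in the maps between their completions, and $\sigma^{\rm ss}$ acts semisimply on them. Hence some equivariant map agrees with our isomorphism modulo $\mathfrak m$. By Nakayama's lemma it is surjective on completions. These are isomorphic Noetherian modules, so it is bijective on completions, and therefore on localizations.

**Lemma 2.7.** *Let $\gamma\in G(\breve F)$ be any strongly regular semisimple element. Identify $X_*(T)$ with $X_*$, and suppose that the image of $I$ in $W$ fixes $\kappa$. If $\mathbb H_G\ne0$, this image lies in $W_H$.*

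*Proof.* Embed $G$ in a group $\tilde G$ that has the same derived group and whose center is a torus. Let $\tilde T\supset T$ be the corresponding maximal torus. The neutral component of $L\tilde T$ acts on $\mathcal X_G$ and its sheaf. Hence the kernel of $X_*(T)_I\to X_*(\tilde T)_I$ acts trivially on homology. If $\mathbb H_G\neq0$, it follows that $\kappa$ has an $I$-invariant lift to the dual torus of $\tilde T$. The dual group of $\tilde G$ has simply connected derived group, so by Steinberg's theorem the stabilizer of this lift in $W$ is $W_H$. ∎

**2.8.** We call $(\gamma_H,V)$ *simple* if, after conjugation over $\breve F$, one of the following holds. Congruences are modulo $\pi$.

- **(a)** We have $\gamma_H=\pi^\nu t$ with $t\in\mathbf T(\breve{\mathcal O})$, and $\alpha(t)\not\equiv1$ for every root $\alpha$ of $G$ orthogonal to $\nu$. The representation $V$ is irreducible under $\check G$, with extremal weight $\nu$.
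- **(b)** We have $\gamma_H\in\mathbf T(\breve{\mathcal O})$, and $\alpha(\gamma_H)\equiv1$ for exactly one pair of roots $\pm\alpha$ of $G$. These are not roots of $H$, and $V$ is trivial.
- **(c)** We have $\gamma_H\in M(\breve{\mathcal O})$ for a Levi subgroup $M\subset H$ with roots $\pm\alpha$, and no other root of $G$ is trivial on the semisimple part of its reduction. Its image in $\mathrm{PGL}_2$ is $1+\left(\begin{smallmatrix}0&1\\c&b\end{smallmatrix}\right)$ with $\mathrm{val}\,b\ge\mathrm{val}\,c=1$, and $V$ is trivial.

**Lemma 2.9.** *In the simple cases, $\mathbb H_G$ and $\mathbb H_H$ are one-dimensional, with weight equal to degree.*

*Proof.* In case (a), put $M=\mathbf T$. Otherwise let $M\subset G$ be the Levi subgroup with roots $\pm\alpha$, and put $\nu=0$. We may assume $\gamma\in M(\breve F)$. Choose a parabolic subgroup $MN$ such that the roots of $N$ are $\le0$ on $\nu$.

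Write a point of $\mathrm{Gr}_G$ as $mn$, and put $\gamma'=m^{-1}\gamma m$. The point lies in $\mathcal X_G$ exactly when $\gamma'\in\pi^\nu M(\breve{\mathcal O})$ and $\gamma'^{-1}n^{-1}\gamma'n\in N(\breve{\mathcal O})$. As $1-\mathrm{Ad}\,\gamma'^{-1}$ is an automorphism of $\mathrm{Lie}\,N(\breve{\mathcal O})$, this forces $n\in N(\breve{\mathcal O})$. So $\mathcal X_G\subset\mathrm{Gr}_M$, and the same argument applies to $H$.

In case (a), and for $H$ in case (b), the fiber is therefore the discrete set $X_*$. The stalks are lines on open Schubert cells, so their weight equals their degree.

In case (c), the displayed matrix generates a discrete valuation ring, so it fixes exactly one point in each component of $\mathrm{Gr}_M$. Both fibers are $X_*/\mathbb Z\check\alpha$, and $\kappa(\check\alpha)=1$. This gives a line in degree $0$.

It remains to treat $G$ in case (b). Put $e=\mathrm{val}(1-\alpha(\gamma))$. In the tree of $M$, the fixed set of $\gamma$ is the tube of radius $e$ around an apartment. A connected component of $\mathcal X_G$ is thus a chain of Schubert varieties $B_j=\pi^{j\check\alpha}B_0$ of dimension $e$. The intersections $B_j\cap B_{j+1}$ are Schubert varieties of dimension $e-1$. The cohomology of each of these varieties is generated by the translation-invariant ample class. By Mayer–Vietoris, $\mathbb H_G$ is computed by the two-term complex
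$$H^*(B_0)\xrightarrow{\ (1-\kappa(\check\alpha))\,\mathrm{res}\ }H^*(B_0\cap B_1).$$
Since $\kappa(\check\alpha)\ne1$, the result is $H^{2e}(B_0)$. ∎

## 3. Multiplicative Hitchin Fibrations

In this section we construct a variant of the fibrations of [Wa24] that is available in every characteristic. From here through §5 we assume that $W_H\rtimes\Gamma$ has no nonzero invariants in $X_*$.

**3.1.** Let $X'\to X$ be an étale $\Gamma$-cover of smooth projective geometrically connected curves over $k$, and let $g$ be the genus of $X$. Twisting the split forms gives groups $G$ and $H$ over $X$. Fix $\infty\in X(k)$ with a lift to $X'(k)$. Fix also finitely many closed points $x\ne\infty$, the *fixed legs*, with representations $V_x$ of the local $L$-groups. Finally, fix coweights $\mu_1,\dots,\mu_r\in X_*$.

Let $\mathcal M_G$ classify the following data:

1. points $x_1,\dots,x_r$ of $X'$, the *moving legs*, whose images in $X$ are distinct and avoid $\infty$ and the fixed legs;
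2. a $G$-bundle $E$ on $X$, with an automorphism $\phi$ away from the legs;
3. a strongly $G$-regular element $t\in\mathbf T$ conjugate to $\phi(\infty)$.

To $x_i$ we attach the irreducible representation with extremal weight $\mu_i$. At each leg, $\phi$ must lie in the support of the corresponding Satake sheaf. Let $\mathcal Q_G$ be the pullback to $\mathcal M_G$ of the external product of these sheaves. Restricting the representations along $\xi$ gives $\mathcal M_H$ and $\mathcal Q_H$.

We form the products with the sign-modified commutativity constraint of geometric Satake. A closed point $x$ then contributes $\epsilon^{\deg x}f^{V_x}$ to the trace function. These signs multiply to $1$, because the Kottwitz invariants of a global element sum to zero.

Let $S$ classify the moving legs, a section of $G/\!/G$ away from the legs, and a strongly regular lift $t\in\mathbf T$ of its value at $\infty$. We bound the poles of the section by a large constant, using a closed embedding of $G/\!/G$ in a vector bundle. Then $S$ is a scheme of finite type, and we have maps
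$$h_G\colon\mathcal M_G\to S,\qquad h_H\colon\mathcal M_H\to S.$$

Let $U\subset X\times S$ be the open set where the section is defined and strongly regular. It carries a torus $T$, split by an étale $W\rtimes\Gamma$-cover $\tilde U\to U$ that is pointed above $\infty$. A geometric point $s$ of $S$ thus has a monodromy
$$\rho_s\colon\pi_1(U_s,\infty)\to W\rtimes\Gamma.$$
We call $s$ *anisotropic* if $\rho_s$ has no nonzero invariants in $X_*$.

**Lemma 3.2.**

1. *Let $W''\subset W'\subset W\rtimes\Gamma$ be subgroups with $W''$ normal in $W'$, and let $\vartheta\colon\pi_1(X_{\bar k},\infty)\to W'/W''$ be a homomorphism. The locus where $\rho_s$ lands in $W'$ and induces $\vartheta$ is closed.*
2. *Let $Z$ be a normal integral Noetherian scheme over $S$ all of whose geometric points are anisotropic. A section of a $T$-torsor on $U_Z$, given over the generic point of $Z$, extends to $U_Z$.*

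*Proof.* The condition in (1) says that a certain finite étale cover of $U_s$ has a section through a given point above $\infty$. This is constructible. It is stable under specialization, because over a discrete valuation ring such a section extends by normality.

For (2), consider the local ring of $U_Z$ at the generic point of a vertical divisor. The valuation of the section there is a monodromy-invariant cocharacter of $T$, hence zero. So the section extends in codimension one. The torsor is affine, so it extends everywhere. ∎

By (1), the anisotropic locus is open, and we replace $S$ by it. Let $S_H\subset S$ be the closed locus where $\rho_s$ lands in $W_H\rtimes\Gamma$. It contains the image of $h_H$. Over $S_H$ we have a $W_H\rtimes\Gamma$-cover $\tilde U_H\subset\tilde U$, whose degree we denote by $m$.

**Proposition 3.3.** *The maps $h_G$ and $h_H$ are proper with finite diagonal.*

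*Proof.* The argument follows [Ng06, Wa24], and we give it for $G$. The case of $H$ is the same, since $S_H$ is closed.

For finite type, we must bound the bundles $E$. Their degree is bounded because the center is anisotropic. Suppose that the pullback of $E$ to $X'$ is very unstable. For some reduction to a maximal parabolic, the degree of the highest weight line then exceeds all other slopes of the associated bundle by more than the pole order of $\phi$. Hence $\phi$ preserves this reduction; compare [Va04]. Such reductions are unique, so their intersection descends to $X$. Generically, this puts $T$ in a proper parabolic subgroup, contradicting anisotropy.

Next let $D$ be a discrete valuation ring over $S$ with algebraically closed residue field, and take a point of $\mathcal M_G$ over its fraction field. Let $B$ be the completed local ring of $X_D$ at the generic point of the special fiber. Its residue field has dimension $\le1$. So over $B$ there is a pair $(E,\phi)$ with the prescribed class.

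Over $\mathrm{Frac}\,B$, this pair differs from ours by a $T$-torsor. The torsor is determined by its residue, a torsion class in the Galois cohomology of $X_*(T)$, which a ramified extension of $D$ kills. After that extension, our pair extends in codimension one. A $G$-bundle extends across closed points of a regular surface [CS79, Theorem 6.13]. Then $\phi$ extends by normality, and the conditions at the legs are closed.

Finally, isomorphisms over $\mathrm{Frac}\,D$ extend by Lemma 3.2(2) and normality. The diagonal is therefore proper, and it is affine, so it is finite. ∎

**Proposition 3.4.** *Let $a\in S_H(k)$ satisfy the following conditions:*

- *the cover $\tilde U_{H,a}$ is geometrically connected;*
- *at each moving leg $x_i$, the class of $a$ is of type 2.8(a) with $\nu=\mu_i$;*
- *every member of some basis of $X_*$ occurs more than $\max(0,(2g-2)m)$ times among the $\mu_i$.*

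*Then, over a neighborhood of $a$, the complexes $\mathcal Q_G$ and $\mathcal Q_H$ are pullbacks of Satake sheaves along smooth maps, up to shift and twist. They are pure of weight $0$.*

*Proof.* By the proof of Lemma 2.9, at any point above $a$ the field $\phi$ has the form $\pi^{\mu_i}t$ near $x_i$. In particular it lies in an open Schubert cell. By properness, it suffices to show that evaluation at the fixed legs, with values in truncated local Hecke stacks, is smooth at such a point.

The stack $\mathcal M_G$ is étale over the preimage of the diagonal of $\mathrm{Bun}_G^2$ in the global Hecke stack. Evaluation is smooth on that Hecke stack. So we must show that its fibers are transverse to the diagonal. By Serre duality, a failure of transversality gives a nonzero
$$\eta\in H^0(X,\mathrm{ad}(E)^*\otimes\omega_X)$$
which annihilates the difference of the deformations of the two bundles along such a fiber.

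First reglue both bundles simultaneously at a point of $U_a$. This shows that $\phi$ fixes $\eta$, so $\eta$ takes values in $\mathfrak t^*=(\mathfrak g^*)^T$. Let $\tilde X$ be the smooth compactification of $\tilde U_{H,a}$. For $\mu\in X_*$, the pairing $\langle\eta,\mu\rangle$ is a rational section of the pullback of $\omega_X$ to $\tilde X$.

This section is regular, because $\mathfrak t^*\to\mathfrak g^*/\!/G$ is finite. The finiteness holds in any characteristic: a vector fixed by a maximal torus has closed orbit, so $\mathfrak t^*$ meets the null cone only in $0$.

Now move the leg $x_i$. The resulting class has principal part $\mu_i/\pi$, so $\langle\eta,\mu_i\rangle$ vanishes at a point of $\tilde X$ above $x_i$. The line bundle has degree $(2g-2)m$. Hence $\langle\eta,\mu\rangle=0$ for all $\mu$ in a basis, and $\eta=0$. The same proof works for $H$. ∎

**3.5.** A coweight $\mu\in X_*$ and a point of $\tilde U$ define a modification of the trivial $T$-torsor at the underlying point of $U$. Twisting by it gives an automorphism of $\tilde U\times_S\mathcal M_G$ over $\tilde U$ that preserves $\mathcal Q_G$. Using the point above $\infty$, we get an action of $X_*$ on $h_{G*}\mathcal Q_G$.

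Let $K_G$ be the generalized $\kappa$-eigenspace of this action. It is a direct summand defined over $k$. Define $K_H$ in the same way.

**3.6. Product formula.** Let $s$ be a geometric point of $S$. Choose a *base point*, meaning a pair $(E,\phi)$ of class $s$ over a dense open set $X-\Sigma\subset U_s$. Put $\mathcal X=\prod_{x\in\Sigma}\mathcal X_{G,x}$.

Choose a smooth model $\mathcal T$ of $T$ over $X$, with congruence level at $\Sigma$ so deep that its arc groups act trivially on $\mathcal X$. This is possible by 2.3. For $s\in S_H$ we use the same model for $G$ and $H$. Let $P$ be the smooth commutative group of $\mathcal T$-torsors, and put
$$Q=\prod_{x\in\Sigma}(L_xT/L_x^+\mathcal T)_{\rm red}.$$
Gluing gives a homomorphism $Q\to P$ with the following properties.

- The group $\pi_0(P)$ is the group of $\rho_s$-coinvariants of $X_*$, hence finite [Ko85, Lemma 2.2], [Ng06, §6].
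- The group $Q^0$ is affine. By anisotropy, $Q^0\to P$ has finite kernel.
- The quotient $P^0/Q^0$ is an abelian variety, generated by differences of the modifications in 3.5.

For the last property, note that norm maps of tori over a local field with algebraically closed residue field are surjective. So $P/Q^0$ is a quotient of $\mathrm{Pic}\otimes X_*$, formed for the smooth compactification of $\tilde U_s$.

Gluing also gives a map
$$[(\mathcal X\times P)/Q]\longrightarrow\mathcal M_{G,s}.\tag{3.1}$$
It is an equivalence on geometric points. Indeed, over $X-\Sigma$ any pair differs from the base point by a $T$-torsor, and that torsor is trivial on the punctured discs. The source is proper by 2.3 and the properties above. So (3.1) is a universal homeomorphism. Under it, $\mathcal Q_G$ comes from $\mathcal X$, and the modifications of 3.5 are translations by $P$.

**3.7.** Suppose now that these data are defined over a finite field. Then $P^0=A\cdot Q^0$, where $A$ is the largest abelian subvariety of $P^0$; see [Ng10, §7.5]. Moreover $P(\bar k)$ is torsion.

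Let $\tilde A\subset P$ be the proper subgroup generated by $A$ and the image of $X_*$, and let $Q'$ be its preimage in $Q$. Then $Q'\to\pi_0(Q)$ is onto with finite kernel. For a small enough lattice $\Lambda$, the source of (3.1) is
$$[(\mathcal X/\Lambda\times\tilde A)/(Q'/\Lambda)].$$

Apply the Künneth formula, noting that $Q'\cap Q^0$ acts trivially on the cohomology of $\mathcal X/\Lambda$. The $\kappa$-part vanishes unless $\rho_s$ fixes $\kappa$. If $\rho_s$ does fix $\kappa$, then for any unipotent representation $L=\boxtimes_xL_x$ of $\pi_0(Q)$,
$$H^*(\mathcal M_{G,s},\mathcal Q_G\otimes L)_\kappa=H^*(A)\otimes\bigotimes_{x\in\Sigma}\mathbb H_{G,x}(L_x).\tag{3.2}$$
The same formula holds for $H$, with the same $A$. The factor $H^*(A)$ acts by cup product, through the projection to the proper group $P/Q$, whose neutral component is isogenous to $A$.

## 4. Counting Points

In this section we pass from the numerical fundamental lemma to the complexes $K_G$ and $K_H$.

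**Proposition 4.1.** *After removing from $S$ a closed subset disjoint from $S_H$, the complexes $K_G$ and $K_H$ are supported on $S_H$. They have the same trace function over every finite extension of $k$.*

*Proof.* Suppose that the stalk of $K_G$ at $s\in S(\bar k)$ is nonzero. By 3.7, $\rho_s$ lands in the stabilizer $W'$ of $\kappa$ in $W\rtimes\Gamma$. By (3.2) and Lemma 2.7, its projection to $W'/W_H$ is unramified on $X$. There are finitely many such homomorphisms, and by Lemma 3.2(1) they define disjoint closed subsets. One of these is $S_H$, and we remove the others.

Let $s\in S_H(k')$. Both groups are quasi-split over $k'(X)$, so $s$ is represented by rational elements $\gamma$ and $\gamma_H$ [Ko82, Gi04]. Use them as base points. By (3.2), (2.3) and the sign convention in 3.1, the two traces are
$$\#A(k')\prod_x\mathbf O^\kappa_\gamma(f^{V_x})\qquad\text{and}\qquad\#A(k')\prod_x\mathbf{SO}_{\gamma_H}(f^{V_x\circ\xi}).$$
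Here $x$ runs over the places of $k'(X)$, and $V_x$ is trivial away from the legs. They agree by (2.1) and the product formula $\prod_x\Delta_{0,x}=1$. ∎

## 5. Correspondences

In this section we construct an isomorphism $K_H\to K_G$ with controlled support. We assume that the conclusions of Propositions 3.4 and 4.1 hold over all of $S$.

**5.1.** For a map $z=(p_H,p_G)\colon Z\to\mathcal M_H\times_S\mathcal M_G$ of finite type, put
$$\mathcal C_Z=\mathbb D\,z^*(\mathcal Q_H\boxtimes\mathbb D\mathcal Q_G),\qquad \mathrm{Corr}(Z)=H^0(Z,\mathcal C_Z)=\mathrm{Hom}(p_H^*\mathcal Q_H,p_G^!\mathcal Q_G).$$
The complex $\mathcal C_Z$ has weights $\ge0$. If $z$ is proper, an element of $\mathrm{Corr}(Z)$ induces a map $h_{H*}\mathcal Q_H\to h_{G*}\mathcal Q_G$ over $\bar k$. By inclusion and projection it induces a map $K_H\to K_G$.

**Lemma 5.2.** *Let $\mathcal G$ have weights $\le0$ on $Y$, and let $f\colon Y'\to Y$ be an open embedding or a proper surjection. The natural map between $H^i_c(Y,\mathcal G)$ and $H^i_c(Y',f^*\mathcal G)$ is injective in weight $i$. Consequently, $\sigma^{\rm ss}$-invariant correspondences extend from open subsets and lift along proper surjections.*

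*Proof.* In either case the kernel is a quotient of $H_c^{i-1}$ of a complex of weights $\le0$. For an open embedding, this complex is the restriction of $\mathcal G$ to the complement. For a proper surjection, it is the cone of $\mathcal G\to f_*f^*\mathcal G$, whose stalks are $\tilde H^*(f^{-1}(y))\otimes\mathcal G_y$. The last assertion follows by duality. ∎

**5.3.** Consider a point $(E,\phi)$ of $\mathcal M_G$ or $\mathcal M_H$ lying over $S_H$. On $\tilde U_H$ there is a tautological section of $\mathbf T$. The trivializations of $E$ carrying $\phi$ to this section form a $\mathbf T$-torsor. Its norm is a $T$-torsor on $U$, which we denote by $\tau_G$ or $\tau_H$.

We write $T$-torsors additively. Twisting $(E,\phi)$ by a $T$-torsor $t$ changes $\tau$ by $mt$.

**Theorem 5.4.** *There exist a normal $k$-scheme $Z$ finite over $\mathcal M_H\times_S\mathcal M_G$ and an integer $e>0$ such that:*

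1. *the torsors $e\tau_H$ and $e\tau_G$ are isomorphic on $U_Z$;*
2. *some $\sigma^{\rm ss}$-invariant element of $\mathrm{Corr}(Z)$ induces an isomorphism $K_H\to K_G$.*

The proof occupies the rest of this section.

**5.5. Reduction to one support.** Call a closed substack $C\subset\mathcal M_H\times_S\mathcal M_G$ *balanced* if $\tau_G-\tau_H$ is torsion at each of its geometric generic points. Such a $C$ has a finite cover by a scheme [EHKV01, Theorem 2.7]. After normalizing this cover in finite extensions of its function fields, we obtain (1) generically. Lemma 3.2(2) then gives (1) everywhere. By Lemma 5.2, it suffices to prove (2) for a balanced $C$.

By purity, $K_G$ and $K_H$ are geometrically sums of shifted intersection complexes. Let $S'\subset S_H$ be one of their supports, irreducible over $k$. Let $i\colon S^\circ\to S$ be the inclusion of a smooth dense open subset of $S'$. We shrink $S^\circ$ freely, so that all sheaves considered on it are lisse and commute with base change.

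Write $K_G^*$ and $K_G^!$ for the graded cohomology sheaves of $i^*K_G$ and $i^!K_G$, and put
$$N_G=\mathrm{im}(K_G^!\to K_G^*).$$
Define $N_H$ in the same way. By the support conditions for intersection complexes, these are the graded local systems of the summands with support exactly $S'$. Weights separate their degrees. So by Proposition 4.1 and Chebotarev's theorem, $N_G$ and $N_H$ have the same semisimplification in each degree.

A map $K_H\to K_G$ is an isomorphism if it induces an isomorphism $N_H\to N_G$ for every support. It therefore suffices to treat one support at a time. We then take the union of the resulting balanced substacks and a general linear combination of the correspondences. Fix $S'$ from now on.

**5.6. Construction of $C$.** Apply 3.6 at a geometric generic point $s$ of $S'$. We use points of $\mathcal M_{H,s}$ and $\mathcal M_{G,s}$ as base points, with $X-\Sigma=U_s$. Let $\delta\in P$ represent the value of $\tau_G-\tau_H$ at this pair.

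The group $\pi_0(P)$ is finite and $P^0/Q^0$ is divisible. Hence there is a finite set $\Phi\subset P$, meeting every component, such that $\delta+mf$ is torsion modulo $Q^0$ for all $f\in\Phi$.

In the products of local fibers for $H$ and $G$, choose finite unions $\mathcal X'_H$ and $\mathcal X'_G$ of irreducible components whose $Q$-translates cover. They are stable under $Q^0$. Let $C$ be the closure of the image of
$$P\times\Phi\times\mathcal X'_H\times\mathcal X'_G\longrightarrow\mathcal M_H\times_S\mathcal M_G,\qquad(t,f,x,y)\longmapsto([x,t],[y,t+f]).$$
On this image $\tau_G-\tau_H=\delta+mf$, so $C$ is balanced. Put $C^\circ=C|_{S^\circ}$.

After dividing by a lattice, all the data used here and in 3.6 are of finite presentation. They therefore spread out over a finite cover of $S^\circ$. In the next two steps, $s$ is a $\bar k$-point of $S^\circ$ and we use the specialized data at a point above it. As in 3.7, we have $P^0=A\cdot Q^0$. Put
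$$Y_H=[\mathcal M_{H,s}/A],\qquad Y_G=[\mathcal M_{G,s}/A].$$
The fiber $C_s$ is stable under the diagonal action of $A$. Since $P=\Phi+A+Q^0$, the map
$$[C_s/A]\longrightarrow Y_H\times Y_G\tag{5.1}$$
is surjective.

**5.7. Cap and cup products.** The projection to $P/Q$ is $A$-equivariant. By Leray–Hirsch,
$$H^*(\mathcal M_{G,s},\mathcal Q_G)=H^*(A)\otimes H^*(Y_G,\mathcal Q_G).\tag{5.2}$$
The same holds for $H$, and for $\mathbb D\mathcal Q_G$, which is again a pullback of Satake sheaves. Cap products with $H_1(A)$ and cup products with $H^1(A)$ act on the first factor, and together they generate $\mathrm{End}\,H^*(A)$.

We claim that $N_{G,s}$ is stable under both. For cup products, this holds because $N_{G,s}$ is the image of a map induced by a morphism of complexes on $\mathcal M_{G,s}$.

For cap products, we use the automorphisms of 3.5. They exist over all of $S$, and $\tilde U\to S$ is smooth. Slant product with classes in $H_1(\tilde U_s)$ therefore gives operators of degree $-1$ that commute with $K_G^!\to K_G^*$. Up to nonzero scalars, they are cap products with the images of these classes in
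$$H_1(P^0)=H_1(A)\oplus H_1(Q^0).$$
By 3.6, the span of these images surjects onto $H_1(A)$. The two summands have weights $-1$ and $-2$, so the span contains $H_1(A)$. This proves the claim, and the same argument applies to $H$. By purity, the operators of weight $-2$ kill $N_H$ and $N_G$.

Let $\mathbb E\subset\mathcal End(N_H\oplus N_G)$ be the lisse sheaf on $S^\circ$ spanned by the slant products. Its stalk at $s$ is $H_1(A)$. Put $\bar N_G=N_G/\mathbb EN_G$, and define $\bar N_H$ likewise. On stalks, a bar will always denote coinvariants for $H_1(A)$.

By the claim, $N_{G,s}$ is the tensor product of $H^*(A)$ with a subspace of the second factor of (5.2), and similarly for $H$. It follows that:

- $N_H$ and $N_G$ are free over $\bigwedge\mathbb E$;
- the map $\bar N_{H,s}\to\bar K^*_{H,s}$ is injective;
- the map $\bar K^!_{G,s}\to\bar N_{G,s}$ is surjective.

By cancellation, $\bar N_H$ and $\bar N_G$ have the same semisimplification in each degree. They are pure, so by [BBD82, 5.3.9] there is a $\sigma^{\rm ss}$-invariant geometric isomorphism
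$$\bar\theta\colon\bar N_H\xrightarrow{\ \sim\ }\bar N_G.$$

**5.8. Lifting at a point.** Let $\mathcal C$ be the direct image of $\mathcal C_{C^\circ}$ on $S^\circ$. A section of $\mathcal H^0(\mathcal C)$ induces a map $K_H^*\to K_G^!$, and hence a map $N_H\to N_G$. Let $\mathcal I$ be the lisse subsheaf of the weight $0$ part of $\mathcal H^0(\mathcal C)$ on which the latter map commutes with $\mathbb E$. We claim that
$$\mathcal I\longrightarrow\mathcal Hom^0(\bar N_H,\bar N_G)\tag{5.3}$$
is surjective, where the superscript means maps of degree $0$.

We check this at $s$. Put $n=\dim S^\circ$ and $\mathcal Q'=\mathbb D\mathcal Q_G[-2n](-n)$. Then $K^!_{G,s}$ is dual to the $\kappa^{-1}$-part of $H^*(\mathcal M_{G,s},\mathcal Q')$, and
$$\mathcal H^0(\mathcal C)_s=H^0(C_s,\mathcal Q_H\boxtimes\mathcal Q')^*.$$

By the last two assertions in 5.7, any map $\bar N_{H,s}\to\bar N_{G,s}$ of degree $0$ is induced by a map $\beta\colon\bar K^*_{H,s}\to\bar K^!_{G,s}$ of degree and weight $0$. The source of $\beta$ is a summand of $H^{2\dim A}(A)\otimes H^*(Y_H,\mathcal Q_H)$. Its target is a summand of the dual of $H^*(Y_G,\mathcal Q')$. So we may regard $\beta$ as a linear form on the top weight part of
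$$H^{-2\dim A}(Y_H\times Y_G,\mathcal Q_H\boxtimes\mathcal Q').$$

By Lemma 5.2 and the surjectivity of (5.1), this form extends to the top weight part of the cohomology of $[C_s/A]$. Compose the extension with integration along the fibers of $C_s\to[C_s/A]$. We obtain an element $u\in\mathcal H^0(\mathcal C)_s$ of weight $0$.

Integration along the fibers kills cap products for the diagonal action. Hence the operator $K^*_{H,s}\to K^!_{G,s}$ defined by $u$ commutes with $H_1(A)$. By the projection formula, it induces a nonzero multiple of $\beta$ on coinvariants. This proves the claim.

**5.9. End of the proof.** The sheaf $\mathcal I$ is pure, hence geometrically semisimple. By (5.3), $\bar\theta$ lifts to a $\sigma^{\rm ss}$-invariant section of $\mathcal I$ over $S^\circ_{\bar k}$. The induced map $N_H\to N_G$ is a map of free $\bigwedge\mathbb E$-modules that is an isomorphism on coinvariants. So it is an isomorphism.

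The obstructions to lifting this section to $\mathrm{Corr}(C^\circ)$ lie in subquotients of $H^{j+1}(S^\circ,\mathcal H^{-j}(\mathcal C))$. Since $S^\circ$ is smooth and $\mathcal C$ has weights $\ge0$, these groups have weights $\ge1$. The obstructions therefore vanish, and we may choose a $\sigma^{\rm ss}$-invariant lift. By Lemma 5.2 it extends to $C$. In view of 5.5, Theorem 5.4 follows. ∎

## 6. Proof of the Homological Fundamental Lemma

In this section we prove Theorem 2.5. We place the given local class in a global class that is simple at every other point.

**6.1. Preliminary Reductions.** We make three reductions.

*First, we may assume that the center of $H$ is anisotropic.* By ellipticity, its maximal split torus $Z_0$ is central in $G$. Multiplying $\kappa$ by an invariant central element of $\check G$ twists both sides by the same character of the component group. Multiplying $\xi(\sigma)$ by such an element scales $\Delta$ and Frobenius on the $H$-side by the same factor. So we may assume that the datum comes from $\bar G=G/Z_0$.

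Discard the summands of $V$ whose central character does not match the Kottwitz invariant of $\gamma$, as they contribute to neither side. Then $\mathcal X_G\to\mathcal X_{\bar G}$ is an $X_*(Z_0)$-torsor. We have $\Pi_{\mathbb Q}=\bar\Pi_{\mathbb Q}\oplus X_*(Z_0)_{\mathbb Q}$, and the component map trivializes the torsor under the second summand. Hence $\mathbb H_G(L)=\mathbb H_{\bar G}(L)$, and similarly for $H$. The transfer factor is unchanged.

*Second, we may enlarge $k$.* More precisely, we may replace it by its extension of degree $n\equiv1\pmod{n_0}$, for a fixed sufficiently divisible $n_0$. For such $n$, the Galois groups of all the splitting fields are unchanged. Each term of the transfer factor is raised to the $n$-th power, so $\Delta$ and $\sigma$ become $\Delta^n$ and $\sigma^n$.

The number $\Delta$ and the eigenvalues of $\sigma$ on all the spaces $\mathbb H_G(L_j)$ and $\mathbb H_H(L_j)$ generate a finitely generated group. We require $n_0$ to kill its torsion. Taking $n$-th powers is then injective on this group, so equivariance for the $n$-th powers implies equivariance.

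*Third, we may perturb $\gamma_H$ and replace $\gamma$ by a stable conjugate.* If $t\in T(F)$ is close to $1$, then $g^{-1}tg$ is integral for all $g$ in either fiber, by 2.3. So multiplication by $t$ changes neither the fibers nor their sheaves, and $\Delta$ is locally constant.

A stable conjugate of $\gamma$ is conjugate to it over $\breve F$. This changes Frobenius by an element of $T(\breve F)$ whose class in $\Pi_\sigma$ is torsion. In $\Pi_{\mathbb Q}$ that element is a coboundary, so a natural automorphism of $L$ absorbs its action on $L$. The remaining scalar, given by $\kappa$, cancels the change in $\Delta$.

**6.2. Construction of a Good Point.** Choose a cover $X'\to X$ as in 3.1. After enlarging $k$, there are as many rational points with any prescribed Frobenius in $\Gamma$ as we need. Choose $v\in X(k)$ at which the global data are the given local data.

The group $H$ splits over a cyclic extension of $k(X)$, so it satisfies weak approximation [Sa81]. Choose $g_0\in H(k(X))$ with the following behavior on a finite set $\Sigma_0$.

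1. At $v$, it is close to the given $\gamma_H$.
2. At $\infty$, it is integral, and its reduction is a strongly $G$-regular element of $\mathbf T(k)$.
3. For each conjugacy class of $W_H$, there is a rational point split in $X'$ where it is integral, with strongly $G$-regular reduction in a torus of that type.
4. For each $\mu$ in a basis of $X_*$, it is of type 2.8(a) with $\nu=\mu$ at more than $\max(0,(2g-2)m)$ rational points split in $X'$.

These conditions are open. By (3) and Jordan's lemma, the arithmetic monodromy of $\tilde U_H$ is all of $W_H\rtimes\Gamma$. By (2), this cover has a rational point, so it is geometrically connected.

**Lemma 6.3.** *After enlarging $k$, there is an element of $H(k(X))$ that satisfies (1)–(4) and is simple at every $x\ne v$, for suitable $V_x$.*

*Proof.* The big cell and the norm map onto the maximal torus give a rational map $\varphi\colon\mathbb P^N\dashrightarrow H$ over $k(X)$. It is smooth at a rational point $o$ with $\varphi(o)=1$. Enlarge $\Sigma_0$ so that, outside it, $\varphi$ is defined and smooth on a fiberwise dense open set $Y$. At the added points, require $g_0$ to be integral with $G$-regular semisimple reduction.

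Let $y$ and $y'$ be $(N+1)$-tuples of sections of a line bundle of large degree. We prescribe their jets along $\Sigma_0$ so that they are close to $o$ there. Such pairs form an affine space over $k$. Evaluation on $1$-jets at any point outside $\Sigma_0$ is surjective. For a general pair, the product
$$g_0\varphi(y)\varphi(y')$$
is defined and satisfies (1)–(4). We check simplicity at three kinds of points outside $\Sigma_0$.

First fix $y$, and consider the finitely many $x$ where $g_0$ is not integral or $y(x)\notin Y$. For general $y'$, the element $\varphi(y')$ is integral at $x$ with general reduction. By the Cartan decomposition, our product is conjugate to $\pi^\nu h$, where $h$ is integral with general reduction. The Iwahori factorization conjugates it into the Levi subgroup centralizing $\nu$, with general Levi component. So it is of type (a).

Second, the points where $y'(x)\notin Y$ are treated in the same way, by fixing $y'$ and varying $y$.

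At the remaining points, the product is integral and its $1$-jet depends smoothly on $(y,y')$. The $1$-jets that fail to be of type (a), (b) or (c) form a subset of codimension at least $2$. Indeed, at a general point of the divisor where some root of $G$ is trivial, only one pair $\pm\alpha$ is trivial. If $\alpha$ is a root of $H$, then $\mathrm{val}\,c=1$ is a nonempty open condition on the jets through this point. As $x$ varies in one dimension, a general pair $(y,y')$ avoids the bad jets everywhere.

Each of these three constructible conditions holds on a dense open subset of the affine space. Their intersection has a rational point after enlarging $k$. In case (a), the orbit $W\nu$ is stable under Frobenius at $x$, so the required representation extends to the local $L$-group. ∎

**6.4. From Global to Local.** Let $\gamma_H$ now denote the element given by Lemma 6.3, and let $\gamma\in G(k(X))$ match it. Take the points in (4) as the moving legs. Take $v$, and the other points of type (a) with $\nu\ne0$, as the fixed legs, with $V_v=V$. We obtain a point $a\in S_H(k)$ satisfying the hypotheses of Proposition 3.4.

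Shrink $S$ around $a$, and let $Z$ and $\theta\in\mathrm{Corr}(Z)$ be given by Theorem 5.4. Apply 3.6 and 3.7 at $a$, with base points $\gamma$ and $\gamma_H$.

By (3.1), each fiber carries a torsor under $\Pi=\pi_0(L_vT)$. This torsor is induced by the $T$-torsor that compares a Higgs bundle with the base point on the punctured disc at $v$. On that disc, $\tau$ is $m$ times the comparison torsor, plus its value at the base point. The latter value is torsion in $H^1(F,T)$.

By Theorem 5.4(1), the two $\Pi_{\mathbb Q}$-torsors therefore become isomorphic on $Z_a$, over $k$. So for unipotent $L$ we have $p_H^*L\cong p_G^*L$ on $Z_a$, naturally in $L$. Restricting $\theta$ to the fiber and tensoring with $L$ gives
$$\theta_L\colon H^*(\mathcal M_{H,a},\mathcal Q_H\otimes L)_\kappa\longrightarrow H^*(\mathcal M_{G,a},\mathcal Q_G\otimes L)_\kappa .$$

These maps are natural in $L$ and compatible with long exact sequences. For trivial $L$, the map is an isomorphism by Theorem 5.4(2). By the five lemma, it is an isomorphism for all unipotent $L$. For $L=L_j$, the assignment $\theta\mapsto\theta_L$ commutes with Frobenius, so $\theta_L$ commutes with $\sigma^{\rm ss}$.

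**6.5.** We now remove the global factors. The $\bar k$-points of $P/Q$ are the isomorphism classes of $T$-torsors on $X-\Sigma$. By Theorem 5.4(1), the difference of the two projections $Z_a\to P/Q$ becomes constant after multiplication by $em$. Hence the two pullbacks of $H^1(A)$ to $Z_a$ agree, and $\theta_L$ is linear over $H^*(A)$.

Put $D_G=\bigotimes_{x\ne v}\mathbb H_{G,x}$, and define $D_H$ likewise. Using (3.2) and reducing $\theta_L$ modulo $H^{>0}(A)$, we obtain natural graded isomorphisms
$$\mathbb H_{H,v}(L)\otimes D_H\xrightarrow{\ \sim\ }\mathbb H_{G,v}(L)\otimes D_G,$$
which commute with $\sigma^{\rm ss}$ for $L=L_j$.

By Lemma 2.9, $D_G\otimes D_H^{-1}$ is a line whose weight equals its degree. We compute its trace from (2.3), from (2.1) at the places $x\ne v$, and from the product formulas for the signs and the transfer factors:
$$\mathrm{str}(\sigma\mid D_G\otimes D_H^{-1})=\epsilon_v(\gamma)\epsilon_{H,v}(\gamma_H)\prod_{x\ne v}\Delta_{0,x}^{-1}=\epsilon_v(\gamma)\epsilon_{H,v}(\gamma_H)\Delta_{0,v}.$$
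This number has absolute value $q^{-d/2}$. So the line lies in degree $-d$, and by (2.2) Frobenius acts on it by $\Delta$. This proves Theorem 2.5, and with it Theorem 1.1. ∎
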